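\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\bt}{\mathbf t}
\newcommand{\bb}{\mathbf b}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dive}{div}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Totally geodesic submanifolds as local minimizers]{Totally geodesic submanifolds as local minimizers of the Holmes--Thompson volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berck proved that totally geodesic submanifolds of a Finsler manifold are critical points of the Holmes--Thompson volume. We show, in every dimension and codimension, that if they have no normal conjugate points, then their proper compact parts are strict local minimizers in the Lipschitz topology and, when oriented, are locally calibrated by a closed form. Closed totally geodesic submanifolds of a complete manifold without conjugate points minimize to infinite order. If the metric is analytic they are local minimizers, with no nondegeneracy assumption.
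\end{abstract}

\maketitle

\section{Introduction}

The Holmes--Thompson volume of a Finsler manifold is the normalized symplectic volume of its unit co-ball bundle, and so is closely tied to the geodesic flow. A theorem of Berck \cite{Be} expresses this tie: \emph{totally geodesic submanifolds are critical points of this volume}. Surfaces and hypersurfaces were treated by \'Alvarez Paiva and Berck \cite{AB}, who also showed that the statement is false for the Hausdorff measure. We ask here when these critical points are minima.

In a normed space, the linear forms of Busemann, Ewald and Shephard \cite{BES} show that flat discs minimize among competitors with nearby tangent planes. In dimension two there are global results. They are due to Burago and Ivanov \cite{BI} for flat discs and tori, to Ivanov \cite{I1} for discs with minimizing geodesics, and to Cossarini and Sabourau \cite{CS} for closed reversible Anosov surfaces. In higher dimension the closest result is Ivanov's local monotonicity of the volume with respect to boundary distances \cite{I2}; see also Koehler \cite{K}. It implies that a \emph{simple} disc whose geodesics minimize in the ambient space has least volume among $C^\infty$-close discs with the same boundary. Simplicity excludes topology, trapped geodesics and intrinsic conjugate points. Our first theorem allows all three.

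Throughout, $(M,F)$ is a Finsler manifold of dimension $n$. The metric is smooth and strongly convex, but need not be reversible. Submanifolds $N$ are embedded, connected, without boundary, and of dimension $k$ with $2\le k<n$. For a unit vector $v\in T_xN$, let $\nu_v$ be the orthogonal complement of $T_xN$ for the fundamental tensor $g_v$. If $N$ is totally geodesic, we say that it has \emph{no normal conjugate points} if no nonzero Jacobi field with values in $\nu$ vanishes twice along a geodesic of $N$.

To describe competitors, fix an auxiliary Riemannian metric. A section $u$ of the normal bundle of $N$ for this metric will be called a \emph{transverse field}, and $N_u$ denotes its image under the exponential map. We call $u$ \emph{small} if it is Lipschitz and $\|u\|_{W^{1,\infty}}$ is small enough.

\begin{thmA}
Let $N$ be a totally geodesic submanifold without normal conjugate points, and let $\Omega\subsetneq N$ be compact.
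\begin{enumerate}
\item There is $c>0$ such that every small transverse field $u$ vanishing outside $\Omega$ satisfies
$$\vol(N_u)-\vol(N)\ge c\,\|u\|_{H^1}^2,$$
the difference being computed over $\Omega$.
\item If $N$ is oriented, the Busemann forms of its tangent planes extend to a closed $k$-form $\Theta$ on a neighbourhood of $\Omega$ in $M$. On oriented $k$-planes close enough to the planes $T_xN$, $x\in\Omega$, the form $\Theta$ is at most the Holmes--Thompson density, with equality only on tangent planes of $N$.
\end{enumerate}
\end{thmA}

The second part extends the comparison to real chains with any number of sheets. Its restriction on the planes is necessary, because even in a normed space the density need not be calibrated by any linear form \cite{BES,BI}. Corollary \ref{cor} removes the restriction whenever the Busemann forms are strict calibrations.

The remaining case is that of a whole closed submanifold. The second variation may then have a kernel, and no longer decides the question.

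\begin{thmB}
Let $N$ be a closed totally geodesic submanifold without normal conjugate points.
\begin{enumerate}
\item $N$ is stable. A nonzero field in the kernel of the second variation has no zeros, so the nullity is at most $n-k$. If the nullity is zero, Theorem A(1) holds with $\Omega=N$.
\end{enumerate}
Suppose moreover that every geodesic segment of $N$ is shortest in its homotopy class of paths in $M$. Then:
\begin{enumerate}
\setcounter{enumi}{1}
\item For every $j$ there is $C_j$ such that $\vol(N_u)\ge\vol(N)-C_j\|u\|_{L^2}^j$ for all small $u$.
\item If $(M,F)$ is real analytic, then $\vol(N_u)\ge \vol(N)$ for all small $u$, with equality if and only if $N_u$ is totally geodesic.
\end{enumerate}
\end{thmB}

If $M$ is complete and has no conjugate points, each homotopy class of paths contains a single geodesic, so the hypotheses on geodesics hold automatically. Thus \emph{in a complete analytic Finsler manifold without conjugate points, every compact part of a totally geodesic submanifold is a local minimizer of the volume}. We have not been able to remove analyticity from B(3) in general. We do so for hypersurfaces of complete manifolds without conjugate points, where the minimum is even global (Proposition \ref{hyp}). We also prove, in the smooth category, that projective subspaces are local minimizers for reversible projective metrics on $\R P^m$ and for the metrics of \'Alvarez Paiva and Dur\'an on $\mathbb CP^m$ and $\mathbb HP^m$ (Theorem \ref{proj}).

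The proofs treat the unit bundle of $N$ as a contact submanifold of that of $M$. This shows that the second variation of the volume is exactly $k$ times the Liouville integral of the index form of the geodesics. For Theorem A we make the integrand pointwise positive by adding a divergence, using the Riccati equation as Hopf and Green did \cite{Gr}. For Theorem B we show that if the geodesics of a deformation of $N$ begin to bend at order $t^r$, then the volume exceeds that of $N$ by at least $ct^{2r}$. The use of Gray's argument and the alternative between finite and infinite order are modelled on work of \'Alvarez Paiva and Balacheff on systoles \cite{ABa}. Rigolli \cite{Ri} combined their method with analyticity in a problem on symplectic shadows.

Section 2 measures the gap between the density and the Busemann form. Section 3 contains the facts we need on the geodesic flow, and Section 4 the second variation formula. Theorem A is proved in Section 5. Section 6 proves Theorem B and ends with hypersurfaces and projective spaces.

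\section{Volume and Busemann form}

\subsection{The density}
Let $B^*\subset T^*_xM$ be the dual unit ball and $\epsilon_k$ the volume of the Euclidean unit $k$-ball. A simple $k$-vector $\bb$ spanning a plane $T$ is a volume form on $T^*$. The Holmes--Thompson density $\phi(\bb)$ is $1/\epsilon_k$ times the volume, for this form, of the projection of $B^*$ to $T^*$.

For a unit vector $v$ put $p_v=dF_v=g_v(v,\cdot)$. The map $v\mapsto p_v|_T$ identifies the unit sphere of $T$ with the boundary of its dual ball. Let $\mu_T$ be the probability measure on the unit sphere of $T$ that corresponds to the cone measure of the dual ball. For a unit vector $v\in T$ and $y\in T_xM$, we write $y^\perp$ for the component of $y$ that is $g_v$-orthogonal to $T$. Norms and scalar products of such components are taken with $g_v$.

\subsection{Busemann form}
Let $T$ be oriented by a $k$-vector $\bt$ with $\phi(\bt)=1$. Its \emph{Busemann form} \cite{BES,Be} is the linear form
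$$\beta_T(\bb)=\frac1{k\epsilon_k}\int_{\Sigma}i_\chi \bb,\qquad \Sigma=\{p_v: v\in T,\ F(v)=1\},$$
where $\chi$ is the Euler field of $T_x^*M$. For simple $\bb$, the number $\epsilon_k\beta_T(\bb)$ is the signed volume enclosed by the projection of $\Sigma$ to the dual of the plane of $\bb$. We orient $\Sigma$ so that $\beta_T(\bt)=1$.

\begin{lemma}\label{bus}
For a linear map $A\colon T\to T_xM$, put $\bt_A=\Lambda^k(I+A)\bt$. Then
$$\phi(\bt_A)-\beta_T(\bt_A)=\frac k2\int|(Av)^\perp|^2\,d\mu_T(v)+O(|A|^3).$$
\end{lemma}

\begin{proof}
Let $F_A=F\circ(I+A)$, and measure volumes in $T^*$ with $\bt/\epsilon_k$. Then $\phi(\bt_A)$ is the volume of $\{F_A^*\le1\}$, and $\beta_T(\bt_A)$ is the volume enclosed by the hypersurface $v\mapsto q_v=p_v\circ(I+A)$. For small $A$ this hypersurface is a radial graph with cone measure $(1+O(|A|))\mu_T$. Hence
$$\phi(\bt_A)-\beta_T(\bt_A)=\int\big(F_A^*(q_v)^{-k}-1\big)(1+O(|A|))\,d\mu_T.$$
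Now $F_A^*(q_v)$ is the maximum of $q_v/F_A$ on $T\setminus\{0\}$. For $A=0$ it is attained only in the direction of $v$, and nondegenerately. So for small $A$ it is attained at a point $v+w$ with $w\in T\cap\ker p_v$ and $w=O(|A|)$. With $h_v=g_v-p_v\otimes p_v$, we have
\begin{equation}\label{taylor}
F(v+y)=p_v(v+y)+\tfrac12h_v(y,y)+O(|y|^3).
\end{equation}
Therefore, up to $O(|A|^3)$,
$$F_A^*(q_v)=1-\tfrac12\min_w h_v(w+Av,w+Av)=1-\tfrac12|(Av)^\perp|^2,$$
and the lemma follows.
\end{proof}

\section{Hilbert form and Jacobi fields}

\subsection{Hilbert form}
Let $\pi\colon SM\to M$ be the unit bundle and $\lambda_v=p_v\circ d\pi$ its Hilbert form. Put $\omega=d\lambda$ and $\xi=\ker\lambda$. The Reeb field $X$ of $\lambda$ generates the geodesic flow.

For any submanifold $N$, the restriction of $\lambda$ to $SN$ is the Hilbert form of the induced metric. The measure
$$\mu=\frac{|\lambda\wedge\omega^{k-1}|}{k!\,\epsilon_k}$$
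on $SN$ is invariant under the Reeb field $X_N$ of $SN$. It projects to the Holmes--Thompson measure of $N$, with conditional measures $\mu_x=\mu_{T_xN}$.

Let $E$ be the $\omega$-orthogonal complement of $\xi\cap TSN$ in $\xi$. Since $\xi\cap TSN$ is symplectic, $TSM|_{SN}=TSN\oplus E$. Define
$$K=X_N-X.$$
This field is vertical, since both terms project to $v$ at the point $v$. It lies in $E$, since $\lambda(K)=0$ and $i_K\omega$ vanishes on $TSN$. It is identically zero exactly when $N$ is totally geodesic.

\subsection{Normal Jacobi fields}
We recall the standard description of the linearized flow \cite{Fo,Sh}. Write the geodesic equation as $\ddot x+2G(x,\dot x)=0$, and let $\Gamma=\partial G/\partial v$. For a section $a$ of $\pi^*TM$, the derivative along geodesics $Da=X(a)+\Gamma a$ is compatible with $g_v$. The curvature operator $R=R_v$ is $g_v$-symmetric, and the Jacobi equation is $D^2a+Ra=0$. The map $(\delta x,\delta v)\mapsto(\delta x,\delta v+\Gamma\delta x)$ identifies $\xi_v$ with $\ker p_v\oplus\ker p_v$. In these terms,
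\begin{equation}\label{str}
\omega\big((a,b),(a',b')\big)=\la b,a'\ra-\la a,b'\ra,\qquad [X,(a,b)]=(Da-b,\,Db+Ra).
\end{equation}

Suppose that $N$ is totally geodesic, and put $\tau_v=T_xN\cap\ker p_v$. In coordinates adapted to $N$, the transverse components of $G$ vanish on $TN$, so $\Gamma$ preserves $T_xN$ there. It follows that $D$ preserves $\tau$ and that $\xi\cap TSN=\tau\oplus\tau$. This bundle is invariant under the flow, so $R$ preserves $\tau$ by \eqref{str}. Taking orthogonal complements, $D$ and $R$ preserve $\nu$, and
$$E=\nu\oplus\nu.$$

For a compactly supported section $a$ of $\nu$ over $SN$ we define
$$I(a)=\int_{SN}\big(|Da|^2-\la Ra,a\ra\big)\,d\mu.$$
By \eqref{str} and the invariance of $\mu$, the field $W=(a,Da)$ satisfies
\begin{equation}\label{W}
[X,W]=(0,D^2a+Ra),\qquad \int_{SN}\omega(W,[X,W])\,d\mu=I(a).
\end{equation}

A transverse field $V$ defines the section $V^\perp\colon v\mapsto V(\pi v)^\perp$ of $\nu$. If $\nabla$ is the normal connection of the auxiliary metric, then on compact sets
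\begin{equation}\label{symbol}
DV^\perp=(\nabla_vV)^\perp+O(|V|).
\end{equation}

\subsection{Riccati lemma}
The limit solutions of the Riccati equation used by Hopf and Green need not be smooth on $SN$. We use smooth approximate subsolutions instead.

\begin{lemma}\label{ric}
Let $N$ be totally geodesic without normal conjugate points, and let $\Omega\subset N$ be compact. There is a constant $C_0$ with the following property. For every $\varepsilon>0$ there is a smooth field $U$ of symmetric endomorphisms of $\nu$, defined over a neighbourhood of $\Omega$, such that over $\Omega$
$$|U|\le C_0,\qquad DU+U^2+R\le\varepsilon.$$
\end{lemma}

\begin{proof}
Let $\gamma_v$ be the geodesic with initial vector $v$. Choose $s_0>0$ and a smooth compactly supported function $\eta\colon N\to[0,1]$ such that, for $v\in SN$ over $\Omega$, the segment $\gamma_v([-s_0,s_0])$ exists in $N$ and lies in the interior of $\{\eta=1\}$. The field $(\eta\circ\pi)X$ has a complete flow $\psi_s$ on $SN$. For $s>0$ and $\eta(\pi v)>0$ we have $\psi_{-s}v=\dot\gamma_v(-\theta)$, where $\theta=\theta(s,v)>0$ is smooth.

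Let $J$ be a normal Jacobi tensor along $\gamma_v$ with $J(-\theta)=0$ and $DJ(-\theta)$ invertible. Put $U_s(v)=DJ(0)J(0)^{-1}$. By hypothesis this is well defined, and it is symmetric and smooth in $(s,v)$. Moreover $\la U_sa,a\ra$ is the least value of the index form on $[-\theta,0]$ among normal fields going from $0$ to $a$.

Let $v$ lie over $\Omega$ and let $s\ge s_0$, so that $\theta\ge s_0$. Testing with the field supported in $[-s_0,0]$ that is affine there in a parallel frame gives $U_s\le C_0$. Here $C_0=s_0^{-1}+s_0\sup|R|$, the supremum being taken over the support of $\eta$. Next, continue the minimizing Jacobi field affinely to zero on $[0,s_0]$. The index form of the resulting field on $[-\theta,s_0]$ is nonnegative, which gives $U_s\ge-C_0$.

For small $r$, the endomorphisms $U_{s+r}(\dot\gamma_v(r))$ all come from the same Jacobi tensor. Thus $DU_s+\partial_sU_s+U_s^2+R=0$ over $\Omega$. Put $U=\ell^{-1}\int_{s_0}^{s_0+\ell}U_s\,ds$. The square of a mean of symmetric operators is at most the mean of their squares. Hence
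$$DU+U^2+R\le\frac{U_{s_0}-U_{s_0+\ell}}\ell\le\frac{2C_0}\ell,$$
and it suffices to take $\ell$ large.
\end{proof}

We shall use the lemma through the identity
\begin{equation}\label{square}
|Da|^2-\la Ra,a\ra=|Da-Ua|^2-\la(DU+U^2+R)a,a\ra+X\la Ua,a\ra.
\end{equation}

\section{Second variation formula}

A \emph{deformation} of $N$ is a family $N_t=f_t(N)$, where $f_t$ is a smooth family of embeddings, $f_0$ is the inclusion, and $f_t=f_0$ outside a compact set. The next lemma is a form of Gray's stability argument.

\begin{lemma}\label{gray}
For every deformation there is a smooth family of diffeomorphisms $j_t\colon SN\to SN_t$, with $j_0$ the identity, whose velocity $Y_t=\partial_tj_t$ lies in the bundle $E$ of $N_t$. Let $K_t$ be the field $K$ of $N_t$ composed with $j_t$. Then
\begin{equation}\label{rho}
j_t^*\lambda=\rho_t\lambda,\qquad \partial_t\log\rho_t=\omega(Y_t,K_t),
\end{equation}
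and $\vol(N_t)-\vol(N)=\int_{SN}(\rho_t^k-1)\,d\mu$.
\end{lemma}

\begin{proof}
Start with the parametrization $v\mapsto df_t(v)/F(df_t(v))$ and split its velocity according to $TSN_t\oplus E$. The tangential part pulls back to a compactly supported time-dependent field on $SN$. Composing with the flow of its opposite gives $j_t$.

Since $\lambda(Y_t)=0$, Cartan's formula gives $\partial_tj_t^*\lambda=j_t^*(i_{Y_t}\omega)$. The form $i_{Y_t}\omega$ vanishes on $\xi\cap TSN_t$, and its value on $X_{N_t}$ is $\omega(Y_t,K_t)$. So its restriction to $SN_t$ is $\omega(Y_t,K_t)\lambda$, which proves \eqref{rho}. The volume formula follows from the definition of $\mu$.
\end{proof}

In particular the first variation is $k\int\omega(Y_0,K_0)\,d\mu$. This recovers Berck's theorem; compare also \cite{HS}. More generally, suppose that $K_t=O(t^r)$ with $r\ge1$. Then $\rho_t=1+O(t^{r+1})$, together with all derivatives on $SN$, so the Reeb field of $\rho_t\lambda$ is $X+O(t^{r+1})$. Since $j_t$ sends this field to $X_{N_t}$, we obtain, in local coordinates,
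\begin{equation}\label{vel}
dj_t(X)=X\circ j_t+K_t+O(t^{r+1}).
\end{equation}

\begin{proposition}\label{second}
Let $N$ be totally geodesic, and let $N_t$ be a deformation with initial velocity $V$. Then
$$\frac{d^2}{dt^2}\Big|_{t=0}\vol(N_t)=k\,I(V^\perp)=k\int_{SN}\big(|DV^\perp|^2-\la RV^\perp,V^\perp\ra\big)\,d\mu.$$
If all the $N_t$ are totally geodesic, then $V^\perp$ is a Jacobi field along every geodesic of $N$.
\end{proposition}

\begin{proof}
Write $Y_0=(a,b)\in\nu\oplus\nu$. Since $a-V$ is tangent to $N$, we have $a=V^\perp$. Differentiating \eqref{vel} with $r=1$ gives $\partial_tK_t|_{t=0}=[X,Y_0]$. The left side is vertical, so $b=Da$ by \eqref{str}. By Lemma \ref{gray} the second derivative of the volume is $k\int\omega(Y_0,[X,Y_0])\,d\mu$. Both assertions now follow from \eqref{W}.
\end{proof}

{\bf Riemannian metrics.} Here $k\mu_x$ integrates a quadratic form to its trace, and we recover the classical formula. For $S^k\subset S^n$ it reads $\int|\nabla V|^2-k|V|^2$. An open hemisphere has no normal conjugate points, while every larger cap is unstable. The hypothesis of Theorem A is therefore sharp for spherical caps.

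\section{Calibration of totally geodesic submanifolds}

We first rewrite the second variation with a pointwise positive integrand. We write $j^1V=(V,\nabla V)$.

\begin{proposition}\label{pos}
Under the hypotheses of Theorem A, there are a neighbourhood $N'$ of $\Omega$ in $N$ and a smooth field $P$ of positive definite quadratic forms on $1$-jets of transverse fields over $N'$ such that:
\begin{enumerate}
\item $\int P(j^1V)\,d\vol=I(V^\perp)$ for $V$ compactly supported in $N'$;
\item $P(j^1_xV)=\int|(\nabla_vV)^\perp|^2\,d\mu_x(v)$ whenever $V(x)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N'$ with compact closure $\overline{N'}\ne N$, and apply Lemma \ref{ric} to $\overline{N'}$. The number $\varepsilon$ will be fixed last. With $a=V^\perp$, define two quadratic forms in $j^1_xV$:
$$q=\int|Da-Ua|^2\,d\mu_x,\qquad P_0=q-\int\la(DU+U^2+R)a,a\ra\,d\mu_x.$$
By \eqref{square} and \eqref{symbol}, $P_0$ has properties (1) and (2). By \eqref{symbol} and the bound $|U|\le C_0$, there is $C_1$, \emph{independent of $\varepsilon$}, such that
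$$P_0\ge q-C_1\varepsilon|V|^2,\qquad |\nabla V|\le C_1(\sqrt q+|V|).$$

Every connected noncompact manifold carries a function without critical points. Applying this to $N$ minus a point, we get a function $f$ with $df\neq0$ on $\overline{N'}$. Let $Z=\delta e^{\alpha f}\operatorname{grad}f$. We take gradients for the auxiliary metric and divergences for the Holmes--Thompson measure. Choosing $\alpha$ large and then $\delta>0$ small, we have on $\overline{N'}$
$$\dive Z\ge(2C_1+2)|Z|,\qquad 0<C_1^2|Z|\le\tfrac12.$$
Consequently
\begin{align*}
\dive(|V|^2Z)&\ge|Z|\big((2C_1+2)|V|^2-2|V||\nabla V|\big)\\
&\ge|Z|\big(2|V|^2-2C_1|V|\sqrt q\big)\ \ge\ |Z||V|^2-\tfrac12q.
\end{align*}
The form $P=P_0+\dive(|V|^2Z)$ still satisfies (1) and (2), and
$$P\ge\tfrac12q+(|Z|-C_1\varepsilon)|V|^2.$$
Since $Z$ does not depend on $\varepsilon$, this is positive definite for small $\varepsilon$.
\end{proof}

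\begin{proof}[Proof of Theorem A]
Over $N'$, write the volume element of $N_u$ as $L(j^1u)\,d\vol$, and expand
$$L=1+L_1+L_2+O(|j^1u|^3),$$
with $L_i$ homogeneous of degree $i$ in $j^1u$. Put $L_*=1+L_1+L_2-\frac k2P$. Then, for small jets over a neighbourhood of $\Omega$,
\begin{equation}\label{gap}
L-L_*=\tfrac k2P+O(|j^1u|^3)\ge c\,|j^1u|^2.
\end{equation}
The first variation vanishes, and the second is given by Propositions \ref{second} and \ref{pos}. Hence
\begin{equation}\label{null}
\int\big(L_*(j^1u)-1\big)\,d\vol=0
\end{equation}
for every smooth $u$ compactly supported in $N'$, and by approximation for every Lipschitz one. Integrating \eqref{gap} proves (1).

For (2) we use the correspondence between null Lagrangians and closed forms \cite{OS}, which is elementary in this case. Take coordinates $x^i$ on $N'$ and linear coordinates $y^\alpha$ on the fibres of the normal bundle. By \eqref{null}, the Euler--Lagrange operator of $L_*$ is zero. Let $A^{ij}_{\alpha\beta}\partial_iu^\alpha\partial_ju^\beta$, with $A^{ij}_{\alpha\beta}=A^{ji}_{\beta\alpha}$, be the part of $L_*$ that is quadratic in the derivatives. The vanishing of the principal symbol says that $A^{ij}_{\alpha\beta}$ is antisymmetric in $i,j$. So $L_*$ is a combination of minors of $(\partial_iu^\alpha)$ of order at most two, with coefficients depending on $(x,u)$.

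There is therefore a $k$-form $\Theta_0$ on the normal bundle with $u^*\Theta_0=L_*(j^1u)\,d\vol$ for all local sections $u$. Tangent $k$-vectors of graphs span the $k$-th exterior power, so $\Theta_0$ is unique and hence defined over all of $N'$. Differentiating \eqref{null} in a compactly supported direction $w$ gives $\int u^*(i_wd\Theta_0)=0$. Thus $i_wd\Theta_0=0$ for all vertical vectors $w$. As $d\Theta_0$ has degree $k+1$, it is zero.

We now correct $\Theta_0$ along $N'$. By Lemma \ref{bus} and Proposition \ref{pos}(2), the forms $\beta_{T_xN}$ and $\Theta_0$ agree on the graph of a linear map $A$ up to $O(|A|^3)$. So their difference is a sum of terms
$$c(x)\,dy^{\alpha_1}\wedge\dots\wedge dy^{\alpha_l}\wedge dx^{i_1}\wedge\dots\wedge dx^{i_{k-l}},\qquad l\ge3.$$
Using a partition of unity, we may assume that each $c$ is supported in a chart. Replace $dy^{\alpha_1}$ by $y^{\alpha_1}$ in each term and call the sum $\sigma$. Then $\Theta=\Theta_0+d\sigma$ is closed and equals $\beta_{T_xN}$ at each $x\in N'$. Since $u^*d\sigma=O(|j^1u|^3)$, inequality \eqref{gap} persists, with a smaller $c$, when $L_*$ is replaced by $u^*\Theta/d\vol$. Small jets parametrize the oriented planes close to those of $N$, so this proves (2).
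\end{proof}

If $R$ is negative definite on $\nu$, one can take $U=0$ and $Z=0$ in Proposition \ref{pos}. In that case Theorem A also holds when $N$ is closed and $\Omega=N$.

\begin{corollary}\label{cor}
In Theorem A(2), let $\Omega$ be a smooth domain. Suppose that for each $x\in\Omega$ we have $\beta_{T_xN}<\phi$ on all oriented $k$-planes of $T_xM$ other than $T_xN$. Then $\Omega$ has a neighbourhood in $M$ in which it minimizes volume among all real Lipschitz chains homologous to it. This applies to hypersurfaces of any Finsler manifold, and to Riemannian and Randers metrics in any codimension.
\end{corollary}

\begin{proof}
By Theorem A and compactness, $\Theta\le\phi$ on all planes over a neighbourhood of $\Omega$. Stokes' theorem gives the first assertion.

For a Riemannian metric, $\beta_T$ is the scalar product with $\bt$. Adding a $1$-form to $F$ translates $B^*$ and $\Sigma$, and changes neither $\phi$ nor $\beta_T$. If $k=n-1$, then $\epsilon_k\phi(\bb)$ is the integral of the form $\bb$ over the part of $\partial B^*$ where $\bb$ is positive, while $\epsilon_k\beta_T(\bb)$ is its integral over the part where $\bt$ is positive. The latter is strictly smaller unless $\bb$ is a positive multiple of $\bt$.
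\end{proof}

\section{Closed totally geodesic submanifolds}

In this section $N$ is closed and totally geodesic.

\subsection{Higher variations}
We shall compare volumes through the mean length of the images of geodesics, a quantity in the spirit of Croke and Fathi \cite{CF}.

\begin{proposition}\label{alt}
Suppose that every geodesic segment of $N$ is shortest in its homotopy class in $M$. For every deformation $N_t$, one of the following holds.
\begin{enumerate}
\item Both $K_t$ and $\vol(N_t)-\vol(N)$ vanish to infinite order at $t=0$.
\item $K_t$ vanishes to a finite order $r\ge1$, and there is $c>0$ such that $\vol(N_t)\ge\vol(N)+c\,t^{2r}$ for small $|t|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that every smooth map $\Phi\colon SN\to M$ homotopic to $\pi$ satisfies
\begin{equation}\label{mean}
\int_{SN}F(d\Phi(X))\,d\mu\ge\vol(N).
\end{equation}
Complete the path $s\mapsto\Phi(\dot\gamma_v(s))$, $0\le s\le\ell$, by two tracks of a smooth homotopy. The result is homotopic to $\gamma_v|_{[0,\ell]}$ with fixed ends. So the path has length at least $\ell-C$, where $C$ is independent of $v$ and $\ell$. Integrating over $v$, dividing by $\ell$ and letting $\ell\to\infty$ gives \eqref{mean}.

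If $K_t$ vanishes to infinite order, (1) follows from Lemma \ref{gray}. Otherwise, since $K_t$ is vertical and lies in the bundle $E$ of $N_t$,
$$K_t=t^r(0,b)+O(t^{r+1})$$
for some $r\ge1$ and some smooth section $b\not\equiv0$ of $\nu$.

We now shorten the images under $j_t$ of the orbits by pushing them in the direction of $b$. Let $a=\delta b$, with $\delta>0$ so small that
$$c_0:=\int_{SN}\la a,b\ra\,d\mu-\tfrac12I(a)>0.$$
Extend $W=(a,Da)$ to a compactly supported section of $\xi$ over $SM$, and let $\Psi_s$ be its flow. Put
$$H(s,t)=\int_{SN}(\Psi_s^*\lambda)\big(dj_t(X)\big)\,d\mu.$$
Then $H(0,t)=\int\rho_t\,d\mu$. The Lie derivative of $\lambda$ along $W$ is $i_W\omega$, and $i_X\omega=0$. So \eqref{vel}, \eqref{str} and \eqref{W} give
\begin{align*}
\partial_sH(0,t)&=\int\omega\big(W,dj_t(X)\big)\,d\mu=-t^r\int\la a,b\ra\,d\mu+O(t^{r+1}),\\
\partial_s^2H(0,0)&=\int\omega(W,[X,W])\,d\mu=I(a).
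\end{align*}
By Taylor's formula,
\begin{equation}\label{action}
H(t^r,t)=\int\rho_t\,d\mu-c_0t^{2r}+O(t^{2r+1}).
\end{equation}

It remains to compare this action with a length. Let $h_t=\Psi_{t^r}\circ j_t$ and $\Phi_t=\pi\circ h_t$. We have $d\Psi_s(X)=X\circ\Psi_s+s[X,W]+O(s^2)$. Together with \eqref{vel}, this gives
$$dh_t(X)=X\circ h_t+t^r\big((0,b)+[X,W]\big)+O(t^{r+1}).$$
The coefficient of $t^r$ is vertical by \eqref{W}. Therefore, at a point $v$, the vector $d\Phi_t(X)$ differs from the unit vector $h_t(v)$ by $O(t^{r+1})$. By \eqref{taylor},
$$F(d\Phi_t(X))=\lambda(dh_t(X))+O(t^{2r+2}).$$
Applying \eqref{mean} to $\Phi_t$ and using \eqref{action}, we get
$$\int(\rho_t-1)\,d\mu\ge c_0t^{2r}+O(t^{2r+1}).$$
Since $\rho_t^k-1\ge k(\rho_t-1)$, Lemma \ref{gray} gives (2).
\end{proof}

\subsection{From deformations to neighbourhoods}
Let $\J$ be the kernel of the second variation on transverse fields, and let $\Pi$ be the $L^2$ projection onto it. By Proposition \ref{second} and \eqref{symbol}, the Jacobi operator is strongly elliptic and
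\begin{equation}\label{garding}
I(V^\perp)\ge c\|\nabla V\|_{L^2}^2-C\|V\|_{L^2}^2.
\end{equation}
Thus $\J$ is finite dimensional and consists of smooth fields.

If $F$ is analytic, then so is $N$, since it is locally the image under a Finsler exponential map of an open subset of some $T_yN\setminus\{0\}$. In this case we take the auxiliary metric analytic; the statement of B(3) does not depend on this choice. The following is the usual Lyapunov--Schmidt reduction, as in \cite{Si}.

\begin{lemma}\label{LS}
Suppose that $N$ is stable. There is a smooth family of smooth transverse fields $u_z$, defined for $z$ near $0$ in $\J$, with $u_0=0$ and $\Pi u_z=z$, which has the following properties. For every small $u$, with $z=\Pi u$,
$$\vol(N_u)\ge\vol(N_{u_z})+c\,\|u-u_z\|_{H^1}^2.$$
If $N_u$ is a critical point of the volume, then $u=u_z$. If $F$ is analytic, the map $z\mapsto u_z\in C^{2,\alpha}$ is analytic.
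\end{lemma}

\begin{proof}
Let $\mathcal E(u)$ be the $L^2$ gradient of $u\mapsto\vol(N_u)$, and fix $0<\alpha<1$. The map $u\mapsto\Pi u+(1-\Pi)\mathcal E(u)$, from $C^{2,\alpha}$ to $C^{0,\alpha}$, is smooth near $0$, and analytic if $F$ is. By Schauder theory its differential at $0$ is invertible. Let $u_z$ be the preimage of $z$. Then $\Pi u_z=z$ and $\mathcal E(u_z)\in\J$. Elliptic regularity shows that $u_z(x)$ is smooth in $(z,x)$.

By stability, \eqref{garding} and Rellich's theorem, the Hessian of the volume at $0$ is $H^1$-coercive on $\ker\Pi$. The Hessian at a small field $u'$, evaluated on $w$, differs from it by at most $C\|u'\|_{W^{1,\infty}}\|w\|_{H^1}^2$. Take $w=u-u_z\in\ker\Pi$. The function $s\mapsto\vol(N_{u_z+sw})$ then has derivative zero at $s=0$, and second derivative at least $2c\|w\|^2_{H^1}$ on $[0,1]$. This gives the inequality. It also shows that the derivative at $s=1$ can vanish only if $w=0$.
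\end{proof}

We put $\A(z)=\vol(N_{u_z})-\vol(N)$. We shall use the curve selection lemma \cite{Lo}: if $0$ lies in the closure of a semianalytic set $\mathcal Z$, there is an analytic arc $z(t)$ with $z(0)=0$ and $z(t)\in\mathcal Z$ for small $t>0$.

\begin{proof}[Proof of Theorem B]
(1) Apply Lemma \ref{ric} with $\Omega=N$. By \eqref{square}, every smooth section $a$ of $\nu$ satisfies
$$I(a)\ge\int\big(|Da-Ua|^2-\varepsilon|a|^2\big)\,d\mu\ge\int\Big(\big(|Da|-C_0|a|\big)_+^2-\varepsilon|a|^2\Big)\,d\mu.$$
Letting $\varepsilon\to0$ shows that $I\ge0$, so $N$ is stable. It also shows that $|DV^\perp|\le C_0|V^\perp|$ for $V\in\J$. If such a field vanishes at a point, it vanishes along all geodesics of $N$ issuing from that point, and hence everywhere. So evaluation at a point is injective on $\J$, and $\dim\J\le n-k$. If $\J=0$, Lemma \ref{LS} gives the required inequality.

(2) Let $\A_{2j}$ be the Taylor polynomial of $\A$ of order $2j$ at $0$. Suppose that the set $\{\A_{2j}(z)+|z|^{2j}<0\}$ accumulates at $0$, and select an analytic arc in it. Along this arc, $\A(z(t))\le-\frac12|z(t)|^{2j}$ for small $t>0$. The right side is negative and vanishes to finite order in $t$. This contradicts both alternatives of Proposition \ref{alt} for the deformation $N_{u_{z(t)}}$. Hence $\A(z)\ge-2|z|^{2j}$ near $0$, and so $\A(z)\ge-C_j|z|^j$ on a fixed ball. Now apply Lemma \ref{LS} and the inequality $|\Pi u|\le\|u\|_{L^2}$.

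(3) Parametrize $SN_{u_z}$ by $SN$, using the normalized differential of the graph map. Let $\B(z)$ be the integral against $\mu$ of $|K|^2$, where $K$ is the field of $N_{u_z}$ and the norm comes from an analytic Riemannian metric on $SM$. The integrand is an analytic function of $v$ and of the $2$-jet of $u_z$. So $\B$ is analytic, as is $\A$. Moreover $\B(z)=0$ exactly when $N_{u_z}$ is totally geodesic.

Suppose that the semianalytic set
$$\mathcal Z=\{\A<0\}\cup\{\A=0,\ \B>0\}$$
accumulates at $0$, and select an analytic arc in it. Since $\A(z(t))\le0$ for $t>0$, the second alternative of Proposition \ref{alt} is excluded. By the first, the analytic functions $\A(z(t))$ and $\B(z(t))$ vanish identically. This contradicts $z(t)\in\mathcal Z$.

Thus $\A\ge0$ near $0$, and $\A=0$ implies $\B=0$ there. By Lemma \ref{LS}, $\vol(N_u)\ge\vol(N)$ for small $u$. Equality forces $u=u_z$ and $\B(z)=0$. Conversely, if $N_u$ is totally geodesic, it is critical, so $u=u_z$ and $d\A(z)=0$. By curve selection, an analytic function takes its value at $0$ at all critical points near $0$. Hence $\A(z)=0$.
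\end{proof}

\subsection{Hypersurfaces}
In codimension one, the classical Crofton argument (compare \cite{AB}) replaces analyticity and gives a global conclusion.

\begin{proposition}\label{hyp}
Let $M$ be forward and backward complete and without conjugate points, and let $N$ be a closed totally geodesic hypersurface. Every immersion $f\colon N\to M$ homotopic to the inclusion has volume at least $\vol(N)$.
\end{proposition}

\begin{proof}
After passing to a cover, we may assume that $\pi_1(N)\to\pi_1(M)$ is onto. A path with ends on $N$ is then homotopic to a geodesic of $N$, which is the only geodesic of its class. So a geodesic that crosses $N$ transversally meets it only once.

Let $\mathcal T$ be the set of unit vectors based on $N$ and transverse to it, with the measure $|\omega^k|$. The map $v\mapsto p_v|_{TN}$ is two-to-one onto the open unit co-ball bundle of $N$, and it pulls the canonical $1$-form back to $\lambda$. So $\mathcal T$ has measure $2k!\epsilon_k\vol(N)$. In the same way, $f^*SM$ has measure $2k!\epsilon_k\vol(f)$.

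The flow maps $\mathcal T\times\R$ injectively into $SM$, sending the product measure to $|\lambda\wedge\omega^k|$. Hence almost every geodesic issuing from $\mathcal T$ spends a finite time in each compact set, and is therefore a proper curve. Its intersection number modulo $2$ with $N$ is $1$, so it meets $f(N)$. Following the flow thus defines a smooth map from an open subset of $f^*SM$ onto almost all of $\mathcal T$. This map preserves $\omega$, and the area formula gives the result.
\end{proof}

\subsection{Metrics on projective spaces}
Let $\K$ be $\R$, $\mathbb C$ or $\mathbb H$. For $\K=\R$ the next theorem concerns projective metrics. For the other two it covers the metrics of \'Alvarez Paiva and Dur\'an \cite{AD}, whose projective subspaces were shown to be critical in \cite{Be}. These spaces do have conjugate points.

\begin{theorem}\label{proj}
Let $F$ be a smooth reversible Finsler metric on $\K P^m$ whose $\K$-lines are totally geodesic and whose geodesics are circles in these lines. If $N$ is a projective subspace, then $\vol(N_u)\ge\vol(N)$ for all small $u$, with equality exactly when $N_u$ is a projective subspace.
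\end{theorem}

\begin{proof}
Let $N=\K P^l$. Transverse fields correspond to maps $V\colon\K^{l+1}\setminus\{0\}\to\K^{m-l}$ with $V(zq)=V(z)q$ for $q\in\K\setminus\{0\}$. The linear ones are the velocities of deformations through projective subspaces. By Proposition \ref{second} they give normal Jacobi fields.

\emph{Stability.} Let $\gamma$ be a geodesic of $N$, of period $\ell$. It lies in a $\K$-line. On this line the linear fields form a space whose real dimension is twice the real codimension of $N$, and each nonzero one vanishes at no more than one point. So they give all the normal Jacobi fields along $\gamma$. In particular these fields are periodic, and no time in $(0,\ell)$ is normally conjugate to $0$.

Given $V$, choose a linear $V_0$ with the same value at $\gamma(0)$. The index forms of $V^\perp$ and $(V-V_0)^\perp$ over $[0,\ell]$ are equal. The second field vanishes at both ends, so this common value is nonnegative, and it is zero only if $V^\perp$ is a Jacobi field. Averaging over orbits gives $I(V^\perp)\ge0$. If $V\in\J$, then $V^\perp$ is a Jacobi field along almost every geodesic, and by continuity along all of them. So $V$ agrees with a linear field along each geodesic.

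\emph{The kernel.} We show that such a $V$ is linear. It suffices to do so on each $\K$-line, and for $\K=\R$ there is nothing more to prove. Use homogeneous coordinates $(z_0,z_1)$ on the line, and subtract a linear field so that $V(0,1)=0$. In the chart $w=z_1z_0^{-1}\in\K$, the geodesics through $[0:1]$ are real affine lines $c(e)+\R e$. There is one for each direction $\R e$, and they cover $\K$. We take $|e|=1$ and $c(e)\perp e$. Then $c$ is even, and it is continuous because a circle is determined by its $2$-jet at a point.

On each of these lines $V(1,w)$ is constant. Letting $w\to\infty$ in $V(1,w)=V(w^{-1},1)w$, we find that the constant is $B(\bar e)e$, where $B$ is the differential of $V(\cdot,1)$ at $0$. Each real component of this expression is a quadratic form in $e$. Suppose that one of them is not constant on the unit sphere. Let $E_+$ be its top eigenspace and $E_-=E_+^\perp$. Then no line of our family with direction in $E_+$ meets one with direction in $E_-$.

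Let $\mathcal L_\pm$ be the tautological line bundle over the real projective space of $E_\pm$, and consider
$$\mathcal L_+\times\mathcal L_-\to\K,\qquad(\R e_+,w_+,\R e_-,w_-)\mapsto c(e_+)+w_+-c(e_-)-w_-.$$
As $c$ is bounded, this map is properly homotopic to the one obtained by setting $c=0$, which has degree $1$ modulo $2$. So it takes the value $0$, a contradiction. Hence $V(1,w)$ is constant on $\K$, and $V$ is linear.

\emph{Conclusion.} We have shown that $\J$ is the tangent space at $N$ of the manifold of projective subspaces. These subspaces are critical, so by Lemma \ref{LS} those near $N$ are of the form $N_{u_z}$. By the inverse function theorem they account for all small $z$. Thus $d\A\equiv0$, so $\A\equiv0$, and Lemma \ref{LS} gives the theorem.
\end{proof}

\end{document}
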